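\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,hmargin=2.7cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\ve}{\varepsilon}

\title{On critical densities without amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
F\"uhr, Gr\"ochenig, Haimi, Klotz and Romero asked whether a critical density for sampling and interpolation always exists in geometries of exponential growth. We show that for individual sets it does not. Every standard weighted Bergman space on the unit ball of $\C^n$, $n\ge2$, has sampling sets of arbitrarily small density and interpolating sets of arbitrarily large density. Paley--Wiener spaces on hyperbolic spaces of dimension at least three also have sampling sets of arbitrarily small density. For invariant random sets the answer is positive. On homogeneous spaces of arbitrary unimodular groups, we construct invariant sampling processes of every intensity above the critical one, and invariant interpolating processes of every intensity below it.
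\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a metric space with a measure $\mu$, and let $\Hs\subseteq L^2(X,\mu)$ be a Hilbert space with reproducing kernel $k(x,y)=\langle k_y,k_x\rangle$. A separated set $\Lambda\subseteq X$ is \emph{sampling} if $\{k_\lambda\}_{\lambda\in\Lambda}$ is a frame, that is, if there are $A,B>0$ with
\[
A\|f\|^2\le\sum_{\lambda\in\Lambda}|f(\lambda)|^2\le B\|f\|^2\quad\text{for all }f\in\Hs .
\]
It is \emph{interpolating} if $\{k_\lambda\}_{\lambda\in\Lambda}$ is a Riesz sequence, that is, if
\[
A\|a\|^2\le\Big\|\sum_{\lambda\in\Lambda}a_\lambda k_\lambda\Big\|^2\le B\|a\|^2\quad\text{for all }a\in\ell^2(\Lambda).
\]
The lower and upper densities of $\Lambda$ are
\[
D^-(\Lambda)=\liminf_{R\to\infty}\inf_{x\in X}\frac{\#(\Lambda\cap B(x,R))}{\mu(B(x,R))},\qquad
D^+(\Lambda)=\limsup_{R\to\infty}\sup_{x\in X}\frac{\#(\Lambda\cap B(x,R))}{\mu(B(x,R))}.
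\]
For the Paley--Wiener space with compact spectrum $\Omega\subseteq\R^n$, Landau \cite{Lan} proved that sampling sets have $D^-\ge|\Omega|$ and that interpolating sets have $D^+\le|\Omega|$. This was extended to a large class of reproducing kernel Hilbert spaces in \cite{FGHKR}. The threshold cannot be improved. Exponential frames near the critical density were constructed in \cite{NOU,AAC}, and Bownik and van Velthoven \cite{BV1} obtained them on locally compact abelian groups with uniform frame bounds. They later constructed frames \cite{BV2} and Riesz sequences \cite{BV3} near the critical density in the setting of \cite{FGHKR}.

All these results require the boundary of a large ball to be negligible. This fails for nonamenable groups and their homogeneous spaces. Whether a critical density always exists in such geometries, and for Bergman spaces in particular, is stated as an open problem in \cite[Section 1]{FGHKR}. The model for a positive answer is Seip's theorem \cite{Seip} for Bergman spaces on the disc. Seip's densities are obtained by averaging the above quotients over the radius, so after normalization they lie between $D^-$ and $D^+$. His theorem therefore gives a number $d>0$ such that sampling sets have $D^+\ge d$ and interpolating sets have $D^-\le d$. For earlier work on interpolation in the ball see \cite{JMT}, and for sampling of band-limited functions on curved spaces see \cite{Pes}.

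Our first result shows that even these weak inequalities fail in higher dimensions, for every choice of $d$. The spaces involved are defined in Section \ref{sec:spaces}.

\begin{theorem}\label{thm:no}
Let $\ve>0$.
\begin{enumerate}[(i)]
\item Let $n\ge2$ and $\alpha>n$. The Bergman space $A^2_\alpha$ on the unit ball of $\C^n$ has a sampling set $\Lambda$ and an interpolating set $\Lambda'$ with
\[
D^+(\Lambda)\le\ve\qquad\text{and}\qquad D^-(\Lambda')\ge1/\ve .
\]
\item Let $X$ be a rank one symmetric space of noncompact type with $\dim X\ge3$, and let $\Omega\subseteq[0,\infty)$ be compact and of positive measure. Then $\PW_\Omega(X)$ has a sampling set $\Lambda$ with $D^+(\Lambda)\le\ve$.
\end{enumerate}
\end{theorem}

Thus no density lying between $D^-$ and $D^+$ separates sampling from interpolation in the ball, and there is no Nyquist rate on hyperbolic $3$-space. The sampling sets come from comparing two exponents. If a sampling set is moved a distance $\ell$ along the geodesics issuing from a boundary point, its density is multiplied by $e^{-h\ell}$, where $h$ is the exponent of volume growth. By analytic continuation along the geodesic, each lost sample can be replaced by about $e^{\kappa\ell}$ new ones, where $\kappa$ is determined by the width of a strip of analyticity. Above real dimension two we have $\kappa<h$. The change of volume is the effect that is known to disturb density theorems for wavelets \cite[Section 4.1]{Dau}.

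This construction singles out a boundary point. Our second result shows that the Euclidean picture returns for random sets that respect the symmetries of the space. Let $X$ be a proper metric space without isolated points. Let $G$ be a unimodular closed group of isometries acting transitively on $X$, and let $\mu$ be a nonzero invariant Radon measure. Assume that $\Hs\ne\{0\}$ has a continuous kernel and satisfies:
\begin{enumerate}
\item[(I)] For each $g\in G$ there is a function $c_g$ of modulus one with $k(gx,gy)=c_g(x)\overline{c_g(y)}k(x,y)$.
\item[(O)] With $\osc_\delta f(x)=\sup_{y\in B(x,\delta)}\big||f(y)|-|f(x)|\big|$, we have $\|\osc_\delta f\|\le\eta(\delta)\|f\|$ for all $f\in\Hs$, where $\eta(\delta)\to0$ as $\delta\to0$.
\end{enumerate}
By (I), the number $d=k(x,x)$ does not depend on $x$. An \emph{invariant point process} is a random locally finite set $\Lambda\subseteq X$ whose law is $G$-invariant. Its \emph{intensity} $D$ is defined by $\E\,\#(\Lambda\cap V)=D\mu(V)$ for Borel sets $V$.

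\begin{theorem}\label{thm:yes}
Assume (I) and (O). Let $D>0$, $D\ne d$, and $0<A<(\sqrt D-\sqrt d)^2$. There is an invariant point process of intensity $D$ which almost surely is sampling if $D>d$, and interpolating if $D<d$, with lower bound $A$. Its separation constant and its upper bound are nonrandom.

Conversely, an invariant point process that is almost surely sampling has intensity at least $d$, and one that is almost surely interpolating has intensity at most $d$.
\end{theorem}

The theorem applies to all spaces in Theorem \ref{thm:no}, and to those listed in Remark \ref{rem:ex}. The converse part is, in a closely related form, due to Enstad and Raum \cite{ER}; the new part is the existence. The proofs in \cite{BV1,BV2,BV3} select points by means of \cite{BSS} and the solution of the Kadison--Singer problem. Such a selection is not invariant, and without amenability it cannot be made invariant by averaging. We prove instead an invariant restricted invertibility theorem, by maximizing a truncated Fuglede--Kadison determinant over invariant random subsets.

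Two points remain open. Unlike in \cite{BV1}, our upper bound in Theorem \ref{thm:yes} depends on $\Hs$ and not only on $D$ and $d$. Also, we do not decide Theorem \ref{thm:no}(ii) for the hyperbolic plane.

Section \ref{sec:ri} contains the restricted invertibility theorem, and Section \ref{sec:inv} deduces Theorem \ref{thm:yes} from it. Section \ref{sec:hyp}, which is independent of these two, proves Theorem \ref{thm:no}.

\subsection*{Notation}
Balls are open. A set is $\delta$-separated if distinct points of it have distance at least $\delta$, and separated if this holds for some $\delta>0$. For real $x$ we put $\log_+x=\log\max(x,1)$. The letter $C$ denotes positive constants that may change from line to line.

\section{Restricted invertibility for invariant processes}\label{sec:ri}
In this section and the next, $X$, $G$, $\mu$ and $c_g$ are as in Theorem \ref{thm:yes}.

\subsection{The trace}
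We use the mass transport principle; cf.\ \cite{BS}. If $m$ is a countable sum of finite measures on $X\times X$ and is invariant under the diagonal action of $G$, then
\begin{equation}\label{eq:mtp}
m(V\times X)=m(X\times V)\qquad\text{whenever }0<\mu(V)<\infty .
\end{equation}
Indeed, by unimodularity, Haar measure can be normalized so that $\int_G1_V(gy)\,dg=\int_G1_V(g^{-1}y)\,dg=\mu(V)$ for all $y$. Integrating the identity $m(V\times g^{-1}V)=m(gV\times V)$ over $G$ gives \eqref{eq:mtp}.

Let $\Gamma$ be a $\delta$-separated invariant point process of intensity $D_0>0$. An \emph{invariant subset} is a random set $S\subseteq\Gamma$, possibly involving additional randomness, such that the law of $(\Gamma,S)$ is invariant. Let $\omega$ consist of $\Gamma$ and finitely many jointly invariant subsets. An \emph{equivariant field} is an essentially bounded measurable family of operators $Y_\omega$ on $\ell^2(\Gamma)$ such that, for each $g\in G$, almost surely
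\[
Y_{g\omega}(gx,gy)=c_g(x)\overline{c_g(y)}\,Y_\omega(x,y),\qquad x,y\in\Gamma .
\]
These fields form a von Neumann algebra $\M$. The formula
\[
\tau(Y)=\frac1{D_0\mu(V)}\,\E\sum_{x\in\Gamma\cap V}Y(x,x)
\]
does not depend on $V$ and defines a faithful normal state. It is a trace, since \eqref{eq:mtp} applied to the weights $|Y(x,y)|^2$ gives $\tau(Y^*Y)=\tau(YY^*)$. Adding further subsets to $\omega$ enlarges $\M$ and preserves $\tau$. We write $e_S$ for the projection onto $\ell^2(S)$, so that $S$ has intensity $\tau(e_S)D_0$. The diagonal part of $Y$ is denoted by $\diag Y$.

We need three standard facts about finite von Neumann algebras; see \cite{FaKo} for the first two and \cite{FuKa} for the third. If $q$ is a projection and $Y$ is positive and invertible in $q\M q$, then $\tau_q\log Y$ is the trace of the logarithm computed in $q\M q$.
\begin{enumerate}
\item[(T1)] If $Y=Y^*$ and $\|Z\|\le1$, then $\tau\log_+(Z^*YZ)\le\tau\log_+Y$.
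\item[(T2)] If $\phi$ is nondecreasing and $L$-Lipschitz, then $|\tau\phi(Y)-\tau\phi(Y')|\le L\,\tau|Y-Y'|$ for self-adjoint $Y,Y'$.
\item[(T3)] If $Y=(Y_{ij})$ is positive and invertible on $q=q_1+q_2$, then
\begin{align*}
\tau_q\log Y-\tau_{q_1}\log Y_{11}&=\tau_{q_2}\log(Y_{22}-Y_{21}Y_{11}^{-1}Y_{12})\\
&=-\tau_{q_2}\log (Y^{-1})_{22}.
\end{align*}
\end{enumerate}

The next lemma says that the compression to a sparse random set is almost diagonal.

\begin{lemma}\label{lem:sparse}
Let $Y\in\M$ be self-adjoint and let $J_0$ be an invariant subset determined by $\omega$. Obtain $J$ by keeping each point of $J_0$ independently with probability $p$. If $\phi$ is nondecreasing and $L$-Lipschitz with $\phi(0)=0$, then
\[
\tau\phi(e_JYe_J)\ge p\,\tau\big(e_{J_0}\phi(\diag Y)\big)-L\|Y\|p^{3/2}.
\]
\end{lemma}
\begin{proof}
Let $W=e_J(Y-\diag Y)e_J$. Two given points both lie in $J$ with probability at most $p^2$, so $\tau(W^2)\le p^2\|Y\|^2$. Hence $\tau|W|\le\tau(e_J)^{1/2}\tau(W^2)^{1/2}\le\|Y\|p^{3/2}$. Now apply (T2) to $e_JYe_J$ and $e_J\diag Y$.
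\end{proof}

\subsection{The selection theorem}
Restricted invertibility goes back to Bourgain and Tzafriri \cite{BT}. For finite matrices, a bound of the form below was obtained by Ravichandran \cite{Rav}, and related paving problems in von Neumann algebras were studied by Popa and Vaes \cite{PV}. Selecting points by maximizing a determinant is the classical idea behind Fekete points.

\begin{theorem}\label{thm:ri}
Let $P$ be an equivariant field of orthogonal projections that depends only on $\Gamma$. Suppose that $s,c\in(0,1)$ satisfy
\[
\arcsin\sqrt s+\arcsin\sqrt c<\arcsin\sqrt{\tau(P)} .
\]
Then there is an invariant subset $S$ with $\tau(e_S)=s$ and $e_SPe_S\ge c\,e_S$ almost surely.
\end{theorem}

\begin{proof}
\textbf{Step 1.} We set up a variational problem. Put
\[
w=\Big(\frac{1-s}{sc(1-c)}\Big)^{1/2},\qquad
\psi(x)=c+(1-2c)x+\frac{1-x}{w}+c(1-c)wx .
\]
Then $\psi(s)=\sin^2(\arcsin\sqrt s+\arcsin\sqrt c)<\tau(P)$. The slope of $\psi$ is $(1+cw)(1-c-1/w)$, which is positive because $s+c<1$.

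Fix $\gamma\in(0,1)$ and let $p=\gamma^8/9$. For an invariant subset $S$ define
\[
Y_S=e_S(P-c)e_S,\qquad F(S)=\Phi(Y_S)+\tau(e_S)\log(w\gamma),
\]
where $\Phi(Y)=\tau\log_+(Y/\gamma)$. We have $F\le|\log w|$ and $F(\emptyset)=0$. Choose $S$ with
\begin{equation}\label{eq:max}
F(S)\ge\sup F-\gamma^{-2}p^{3/2}\ge-1 .
\end{equation}
Write $e=e_S$, $Y=Y_S$ and $s'=\tau(e)$. Let $q=1_{(\gamma,\infty)}(Y)\le e$, and put $b=\tau(e-q)$. Let $R$ be the inverse of $qY$ in $q\M q$, so that $q\le R\le\gamma^{-1}q$. Since $Y\le1$, we have $F(S)\le b\log\gamma+s'\log w$. Hence
\begin{equation}\label{eq:bad}
b\le\frac{1+|\log w|}{\log(1/\gamma)} .
\end{equation}

\textbf{Step 2.} We compare $S$ with a larger set. Let $M=P-c-PRP$ and $\sigma=\diag M$. Then $\|M\|\le2/\gamma$ and $\sigma\le1$. Let $J$ be obtained from $\{x\notin S:\sigma(x)>1/w\}$ as in Lemma \ref{lem:sparse}, and let $r=1_{(\gamma,\infty)}(e_JMe_J)\le e_J$.

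The compression of $Y_{S\cup J}$ to $q+r$ has the corner $qY\ge\gamma q$, with Schur complement $rMr\ge\gamma r$. It is therefore positive and invertible. By (T1) and (T3),
\[
\Phi(Y_{S\cup J})\ge\Phi(Y)+\Phi(e_JMe_J).
\]
Lemma \ref{lem:sparse} now gives
\[
F(S\cup J)-F(S)\ge p\,\tau\big((1-e)\log_+(w\sigma)\big)-2\gamma^{-2}p^{3/2}.
\]
By \eqref{eq:max}, $\tau((1-e)\log_+(w\sigma))\le3\gamma^{-2}p^{1/2}=\gamma^2$. Since $x\le a+x\log_+(x/a)$ for real $x$ and $a>0$, we obtain
\begin{equation}\label{eq:add}
\tau((1-e)M)\le\frac{1-s'}{w}+\gamma .
\end{equation}

\textbf{Step 3.} We compare $S$ with a smaller set. This time let $J$ be obtained from $\{x\in S:R(x,x)>w\}$. Put $q_1=q\wedge(1-e_J)$ and $q_2=q-q_1$. Then $q_2$ is the range projection of $qe_J$, so $\tau(q_2)\le\tau(e_J)$. Also $e_JRe_J=e_Jq_2Rq_2e_J$ and $q_2Rq_2\ge q_2$. Using (T1), (T3), and (T1) again,
\begin{align*}
\Phi(Y_{S\setminus J})\ge\Phi(q_1Yq_1)&=\Phi(Y)+\tau_{q_2}\log(\gamma\,q_2Rq_2)\\
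&\ge\Phi(Y)+\tau\log_+(e_JRe_J)+\tau(e_J)\log\gamma .
\end{align*}
Lemma \ref{lem:sparse} gives
\[
F(S\setminus J)-F(S)\ge p\,\tau\big(e\log_+(\diag R/w)\big)-\gamma^{-1}p^{3/2}.
\]
As before, $\tau(e\log_+(\diag R/w))\le\gamma^2$. Since $\diag R\le1/\gamma$, it follows that
\begin{equation}\label{eq:rem}
\tau(R)\le s'w+\gamma .
\end{equation}

\textbf{Step 4.} We show that $S$ is large. Since $P^2=P$ and $ePe=Y+ce$,
\[
eP(1-e)Pe=c(1-c)e+(1-2c)Y-Y^2 .
\]
Therefore $\tau((1-e)PRP)=c(1-c)\tau(R)+(1-2c)(s'-b)-\tau(qY)$. Moreover, $\tau((1-e)(P-c))=\tau(P)-c-\tau(Y)$. Subtracting, and using $(e-q)Y\le\gamma$, we get
\[
\tau((1-e)M)\ge\tau(P)-c-(1-2c)s'-c(1-c)\tau(R)-b-\gamma .
\]
Together with \eqref{eq:add} and \eqref{eq:rem}, this yields $\tau(P)\le\psi(s')+b+3\gamma$. By \eqref{eq:bad}, $b\to0$ as $\gamma\to0$. Hence $s'\ge s$ for all small $\gamma$.

\textbf{Step 5.} We let $\gamma\to0$. We have found invariant subsets $S_j$ and projections $z_j$, namely $e-q$, such that
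\[
\tau(e_{S_j})\ge s,\qquad Y_{S_j}\ge-z_j,\qquad\tau(z_j)\to0 .
\]
The space $\mathcal N$ of $\delta$-separated subsets of $X$ is compact and metrizable in the vague topology of counting measures. Along a subsequence, $(\Gamma,S_j)$ converges in law to a pair $(\Gamma,S)$. Here $S$ is an invariant subset and $\tau(e_S)\ge s$.

For $f\in C_c(X)$ and $\Gamma,S\in\mathcal N$, define $v\in\ell^2(\Gamma)$ and $Q_f$ by
\[
v(y)=\sum_{x\in S}f(x)\max\{1-\dist(x,y)/\delta,\,0\},\qquad Q_f(\Gamma,S)=\langle(P_\Gamma-c)v,v\rangle .
\]
If $S\subseteq\Gamma$, then $v=f1_S$. The function $Q_f^-=\max(-Q_f,0)$ is bounded, measurable in $\Gamma$, and continuous in $S$. The map $\Gamma\mapsto Q_f^-(\Gamma,\cdot)\in C(\mathcal N)$ can be approximated in $L^1$ by continuous maps, and the law of $\Gamma$ does not depend on $j$. Hence $\E Q_f^-(\Gamma,S_j)\to\E Q_f^-(\Gamma,S)$.

On the other hand, $|z_j(x,y)|^2\le z_j(x,x)z_j(y,y)$, and the support of $f$ contains boundedly many points of $\Gamma$. Thus
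\[
\E Q_f^-(\Gamma,S_j)\le\E\langle z_jf1_{S_j},f1_{S_j}\rangle\le C_f\,\tau(z_j)\to0 .
\]
So $Q_f(\Gamma,S)\ge0$ almost surely. Letting $f$ run through a countable family that is dense in $C_c(X)$, we obtain $e_SPe_S\ge c\,e_S$ almost surely. Finally, independent thinning reduces $\tau(e_S)$ to $s$.
\end{proof}

\section{Invariant processes near the critical density}\label{sec:inv}
We will apply Theorem \ref{thm:ri} to a very dense process that is almost a tight frame.

\begin{lemma}\label{lem:tight}
For every $\ve\in(0,1)$ there are separated invariant point processes $\Gamma$, with nonrandom separation constant and arbitrarily large intensity $D_0$, such that almost surely
\begin{equation}\label{eq:tight}
(1-\ve)D_0\|f\|^2\le\sum_{x\in\Gamma}|f(x)|^2\le(1+\ve)D_0\|f\|^2\quad\text{for all }f\in\Hs .
\end{equation}
\end{lemma}
\begin{proof}
Since $X$ is homogeneous and has no isolated points, $\mu$ has no atoms. Fix $\delta>0$, and let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes with intensity measure $\mu$. Put $Z_0=\emptyset$. Obtain $Z_j$ by adding to $Z_{j-1}$ those points of $\Pi_j$ that have distance at least $\delta$ from all other points of $Z_{j-1}\cup\Pi_j$. The union $Z$ of the sets $Z_j$ is invariant and $\delta$-separated.

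For fixed $x$, almost surely some $\Pi_j$ has exactly one point in $B(x,2\delta)$, and this point lies in $B(x,\delta)$. In that case $Z$ meets $B(x,2\delta)$. By separability, $Z$ almost surely meets every ball of radius $3\delta$.

For $z\in Z$ put
\[
\theta_z(y)=\frac{1_{B(z,3\delta)}(y)}{\#(Z\cap B(y,3\delta))},\qquad m_z=\int\theta_z\,d\mu .
\]
Then $\sum_z\theta_z=1$, and the numbers $m_z$ lie between two positive constants depending on $\delta$. Given a large $N$, let $n_z=\lceil Nm_z\rceil$. Independently for each $z$, let $\Gamma_z$ consist of $n_z$ independent uniform points of $B(z,\delta/3)$, conditioned to be $\delta'$-separated. Here $\delta'=\delta'(\delta,N)$ is so small that this event has positive probability. The union $\Gamma$ of the sets $\Gamma_z$ is invariant and separated.

If $x\in\Gamma_z$ and $\theta_z(y)\neq0$, then $\big||f(x)|-|f(y)|\big|\le\osc_{4\delta}f(y)$. Apply Minkowski's inequality on the set of such triples $(z,x,y)$, with the measure $n_z^{-1}\theta_z(y)\,d\mu(y)$. This gives
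\[
\bigg|\Big(\sum_{z\in Z}\frac{m_z}{n_z}\sum_{x\in\Gamma_z}|f(x)|^2\Big)^{1/2}-\|f\|\bigg|\le\eta(4\delta)\|f\| .
\]
If $\delta$ is small and then $N$ is large, the ratio of $\sum_{x\in\Gamma}|f(x)|^2$ to $N\|f\|^2$ is uniformly close to one. The expectation of this sum is $D_0\|f\|^2$, so $D_0/N$ is close to one as well.
\end{proof}

The following dimension formula identifies the trace of the relevant projection; cf.\ \cite{ER}.

\begin{lemma}\label{lem:dim}
Let $\Lambda$ be an invariant point process for which the restriction map $T\colon\Hs\to\ell^2(\Lambda)$ is almost surely bounded. Let $P$ and $Q$ be the projections onto $\overline{\operatorname{ran}T}$ and $(\ker T)^\perp$. If $0<\mu(V)<\infty$, then
\[
\E\sum_{\lambda\in\Lambda\cap V}P(\lambda,\lambda)=\int_V\E\|Qk_x\|^2\,d\mu(x).
\]
\end{lemma}
\begin{proof}
Let $T=U|T|$ be the polar decomposition, and put $u_\lambda=U^*\delta_\lambda\in\Hs$. Then
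\[
\int|u_\lambda|^2\,d\mu=P(\lambda,\lambda),\qquad\sum_\lambda|u_\lambda(x)|^2=\|Uk_x\|^2=\|Qk_x\|^2 .
\]
By (I), the assignment $k_x\mapsto c_g(x)k_{gx}$ extends to a unitary operator on $\Hs$. Consequently $|u_\lambda(x)|$ is unchanged when $\Lambda$, $\lambda$ and $x$ are all moved by $g$. Apply \eqref{eq:mtp} to $m(V\times W)=\E\sum_{\lambda\in\Lambda\cap V}\int_W|u_\lambda|^2\,d\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:yes}]
For a sampling process we have $Q=1$ and $P\le1$ in Lemma \ref{lem:dim}, so its intensity is at least $d$. For an interpolating process we have $P=1$ and $Q\le1$, so its intensity is at most $d$.

For the existence, choose $\ve$ with $A':=A/(1-\ve)<(\sqrt D-\sqrt d)^2$. Let $\Gamma$ be as in Lemma \ref{lem:tight}, and put $c=A'/D_0$. The Gram matrix $TT^*=(k(x,y))_{x,y\in\Gamma}$ is an equivariant field, and hence so is its range projection $P$. Lemma \ref{lem:dim} gives $\tau(P)=d/D_0$, and \eqref{eq:tight} gives $TT^*\ge(1-\ve)D_0P$. For large $D_0$ we have
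\begin{equation}\label{eq:angle}
\arcsin\sqrt c<\big|\arcsin\sqrt{D/D_0}-\arcsin\sqrt{d/D_0}\big| .
\end{equation}

Suppose that $D<d$. By \eqref{eq:angle}, Theorem \ref{thm:ri} applies to $P$ with $s=D/D_0$. The resulting set $\Lambda=S$ has intensity $D$ and satisfies $e_STT^*e_S\ge Ae_S$. This is the lower Riesz bound.

Suppose that $D>d$. By \eqref{eq:angle}, Theorem \ref{thm:ri} applies to $1-P$ with $s=1-D/D_0$. It gives $e_SPe_S\le(1-c)e_S$, that is, $\|e_SP\|^2\le1-c$. The set $\Lambda=\Gamma\setminus S$ has intensity $D$, and
\[
\sum_{\lambda\in\Lambda}|f(\lambda)|^2=\|Tf\|^2-\|e_SPTf\|^2\ge c\|Tf\|^2\ge A\|f\|^2 .
\]
In both cases $\Lambda$ inherits its separation and its upper bound from $\Gamma$.
\end{proof}

\section{Hyperbolic spaces and the unit ball}\label{sec:hyp}

\subsection{Horospherical coordinates}
Let $X$ be a rank one symmetric space of noncompact type, normalized to have maximal sectional curvature $-1$. We recall its upper half-space model; see \cite{CDKR}. One has $X=N\times(0,\infty)$, where $N=\mathfrak v\times\mathfrak z$ is a nilpotent group. In the real case $\mathfrak z=0$ and $N$ is Euclidean. If $u^{-1}u'=(z,t)$, then
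\begin{equation}\label{eq:dist}
\cosh\dist\big((u,r),(u',r')\big)=\frac{\big((r^2+r'^2+|z|^2)^2+|t|^2\big)^{1/2}}{2rr'} .
\end{equation}
The formula $\varrho(u,u')=(|z|^4+|t|^2)^{1/4}$ defines a metric on $N$, and \eqref{eq:dist} gives
\begin{equation}\label{eq:comp}
\frac{\big((r^2+r'^2)^2+\varrho^4\big)^{1/2}}{2rr'}\le\cosh\dist\big((u,r),(u',r')\big)\le\frac{r^2+r'^2+\varrho^2}{2rr'} .
\end{equation}
Put $h=\dim\mathfrak v+2\dim\mathfrak z$. A $\varrho$-ball of radius $R$ has Haar measure proportional to $R^h$. The invariant measure $\mu$ is proportional to $r^{-h-1}\,du\,dr$, and $\mu(B(x,R))\asymp e^{hR}$ for $R\ge1$. Translations and dilations of $N$ give isometries $g_{u,r}$ of $X$ that map $o=(0,1)$ to $(u,r)$ and multiply both $\varrho$ and the height by $r$.

For $x=(u,r)$ and $s\in\R$ we write $x_s=(u,re^{-s})$, so that $\dist(x,x_s)=|s|$. Put $\theta=\pi/3$ in the real case and $\theta=\pi/6$ otherwise, and let $\kappa=\pi/(2\theta)$. If $\dim X\ge3$, then $h\ge2$ in the real case and $h\ge4$ otherwise. Hence
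\begin{equation}\label{eq:kappa}
\kappa<h\qquad\text{if }\dim X\ge3 .
\end{equation}

\subsection{The function spaces}\label{sec:spaces}
Let $\Delta$ be the Laplace--Beltrami operator of $X$, and let $\mathcal D=(-\Delta-h^2/4)^{1/2}$. For a compact set $\Omega\subseteq[0,\infty)$ of positive measure, $\PW_\Omega(X)$ is the range of the spectral projection $1_\Omega(\mathcal D)$ on $L^2(X)$.

For $\alpha>n$, the space $A^2_\alpha$ consists of the holomorphic functions $F$ on the unit ball of $\C^n$ with $\int|F|^2(1-|z|^2)^{\alpha-n-1}\,dV<\infty$. The ball is the complex hyperbolic space, with $d\mu=(1-|z|^2)^{-n-1}\,dV$. As usual, we identify $F$ with $f=(1-|z|^2)^{\alpha/2}F\in L^2(X,\mu)$, and define sampling and interpolation in terms of $f$. Then (I) holds for the automorphism group, and $|k(x,y)|=d\cosh^{-\alpha}\dist(x,y)$; see \cite{Zhu}.

For $n\ge2$, the Cayley transform maps the ball onto $\{(z,w)\in\C^{n-1}\times\C:\operatorname{Im}w>|z|^2\}$. The coordinates above are $u=(z,t)$ and $r$, where $w=t+i|z|^2+ir^2$. In these coordinates $h=2n$ and
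\[
\varrho\big((z,t),(z',t')\big)^4=|z-z'|^4+\big(t-t'+2\operatorname{Im}\langle z,z'\rangle\big)^2 .
\]
Up to a fixed factor of modulus one, the elements of $A^2_\alpha$ become the functions $r^\alpha F(z,w)\in L^2(X)$ with $F$ holomorphic. The kernel becomes
\begin{equation}\label{eq:kernel}
k\big((z,w),(z',w')\big)=d\,(rr')^\alpha\Big(\frac{w-\overline{w'}}{2i}-\langle z,z'\rangle\Big)^{-\alpha}.
\end{equation}

\begin{lemma}\label{lem:strip}
Let $\Hs$ be $\PW_\Omega(X)$, or $A^2_\alpha$ with $n\ge2$. Then (I) and (O) hold. Moreover, there are $C,R_0>0$ with the following property. For each $f\in\Hs$ there is $f^\sharp\in L^2(X)$ with $\|f^\sharp\|\le C\|f\|$ such that, for every $x\in X$, the function $s\mapsto f(x_s)$ extends holomorphically to a function $f_x$ on $|\operatorname{Im}s|<\theta$, and
\begin{equation}\label{eq:strip}
|f_x(s)|^2\le C\int_{B(x_{\operatorname{Re}s},R_0)}|f^\sharp|^2\,d\mu .
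\end{equation}
\end{lemma}
\begin{proof}
Let $\Hs=\PW_\Omega(X)$. Then (I) holds with $c_g=1$. For $\beta>h$, let $\varphi(x,y)=C_\beta\cosh^{-\beta}\dist(x,y)$, normalized so that $\int\varphi(x,y)\,d\mu(y)=1$. The integral operator with this kernel is $\widehat\varphi(\mathcal D)$, where $\widehat\varphi$ is the spherical transform. As $\beta\to\infty$, these kernels form an approximate identity, so $\widehat\varphi\to1$ locally uniformly. Fix $\beta$ with $\widehat\varphi\ge1/2$ on $\Omega$. Each $f\in\Hs$ can then be written as
\[
f(x)=\int\varphi(x,y)f_1(y)\,d\mu(y),\qquad\|f_1\|\le2\|f\| .
\]
Put $f^\sharp(x)=\int\varphi(x,y)|f_1(y)|\,d\mu(y)$, so that $\|f^\sharp\|\le2\|f\|$. Since $\log\varphi(\cdot,y)$ is $\beta$-Lipschitz,
\[
f^\sharp(x')\le e^{\beta\dist(x,x')}f^\sharp(x),\qquad|f(x')-f(x)|\le\big(e^{\beta\dist(x,x')}-1\big)f^\sharp(x).
\]
The second inequality gives (O).

Now replace $r$ by $re^{i\vartheta}$ in \eqref{eq:dist}, where $|\vartheta|\le\theta$, and put $a=r'^2+|z|^2$. In the real case, the right side becomes $(ae^{-i\vartheta}+r^2e^{i\vartheta})/(2rr')$. Its real part is at least half of the original value. In the other cases we write
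\[
\varphi=C_\beta(2rr')^\beta\,(a+r^2+i|t|)^{-\beta/2}(a+r^2-i|t|)^{-\beta/2}.
\]
The numbers $a+r^2e^{2i\vartheta}\pm i|t|$ have real part at least $(a+r^2)/2$ and modulus at least $|t|-(a+r^2)$. Hence their modulus is at least $(a+r^2+|t|)/5$. In all cases, $\varphi(x_s,y)$ extends holomorphically to the strip and is bounded there by $C\varphi(x_{\operatorname{Re}s},y)$. Thus $|f_x(s)|\le Cf^\sharp(x_{\operatorname{Re}s})$, which implies \eqref{eq:strip}.

Next let $\Hs=A^2_\alpha$, and put $f^\sharp=f$. The Cauchy estimates at the center of the ball, transported by automorphisms, give for $\delta\le1/2$
\[
|f(x)|^2+\delta^{-2}\big(\osc_\delta f(x)\big)^2\le C\int_{B(x,1)}|f|^2\,d\mu .
\]
This proves (O). The required extension is
\[
f_x(s)=(re^{-s})^\alpha F\big(z,\,t+i|z|^2+ir^2e^{-2s}\big).
\]
For $|\operatorname{Im}s|\le\pi/6$, the point $y$ at which $F$ is evaluated lies at bounded distance from $x_{\operatorname{Re}s}$, and $|f_x(s)|\le2^{\alpha/2}|f(y)|$. This gives \eqref{eq:strip}.
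\end{proof}

\begin{remark}\label{rem:ex}
The Cauchy estimates give (O) in the same way for the standard weighted Bergman spaces on any bounded symmetric domain. Condition (O) also holds whenever each $f\in\Hs$ is the convolution of a fixed continuous, compactly supported kernel with some $f_1$ satisfying $\|f_1\|\le C\|f\|$. So Theorem \ref{thm:yes} also covers Paley--Wiener spaces with compact spectrum on all symmetric spaces of noncompact type, and on nondiscrete second countable locally compact abelian groups.
\end{remark}

\subsection{Sampling sets of small density}
The next theorem proves Theorem \ref{thm:no}(ii) and the first half of Theorem \ref{thm:no}(i).

\begin{theorem}\label{thm:sparse}
Let $\dim X\ge3$, and let $\Hs$ be as in Lemma \ref{lem:strip}. For every $\ve>0$ there is a sampling set $\Lambda$ for $\Hs$ with $D^+(\Lambda)\le\ve$.
\end{theorem}
\begin{proof}
By \eqref{eq:strip} with $s=0$, every separated set satisfies the upper sampling inequality. So only the lower inequality and the density need attention.

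\textbf{Step 1.} We fix a reference set. For $\delta\in(0,1)$ and $j\in\Z$, let $N_j$ be a maximal $\delta e^{-\delta j}$-separated subset of $(N,\varrho)$, and put
\[
Z=\{(u,e^{-\delta j}):j\in\Z,\ u\in N_j\}.
\]
By \eqref{eq:comp}, $Z$ is separated, and every $y\in X$ lies within distance $\delta_1$ of some $z(y)\in Z$, where $\delta_1\to0$ as $\delta\to0$. We have $|f(y)|\le|f(z(y))|+\osc_{\delta_1}f(y)$. Fix $\delta$ such that $\eta(\delta_1)\le1/2$. Integrating over $y$, we find $c_1>0$ with
\begin{equation}\label{eq:ref}
\|f\|_{\ell^2(Z)}\ge c_1\|f\|\quad\text{for all }f\in\Hs .
\end{equation}

A ball of radius $R$ contains at most $Ce^{hR}$ points of $Z$, and $B(x_\sigma,R_0)\subseteq B(x,R_0+|\sigma|)$. So \eqref{eq:strip} gives $\sum_{x\in Z}|f_x(s)|^2\le Ce^{h|\operatorname{Re}s|}\|f\|^2$. Hence there is a constant $C_1$ such that
\begin{equation}\label{eq:bounded}
\Big(\sum_{x\in Z}|e^{-s^2}f_x(s)|^2\Big)^{1/2}\le C_1\|f\|\qquad\text{for }|\operatorname{Im}s|<\theta .
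\end{equation}

\textbf{Step 2.} We define $\Lambda$ and show that it is sampling. Fix $K$ with $C_1\exp(-2Ke^{-\kappa})\le c_1/2$. For $\ell>0$, let $m=\lceil Ke^{\kappa\ell}\rceil$ and
\[
s_j=\ell+\frac{(j-1)\delta}{m},\qquad\Lambda=\bigcup_{j=1}^mZ_{s_j},\qquad\text{where }Z_s=\{x_s:x\in Z\}.
\]
Points of $\Lambda$ at different heights have a height ratio of at least $e^{\delta/m}$. Points at the same height $r$ are $\delta r$-separated for $\varrho$. By \eqref{eq:comp}, $\Lambda$ is separated.

The map $\zeta=\tanh(\kappa s/2)$ takes the strip $|\operatorname{Im}s|<\theta$ conformally onto the unit disc. Let $\mathcal B$ be the Blaschke product with the zeros $\zeta_j=\tanh(\kappa s_j/2)$. Since $\tanh(x/2)\le\exp(-2e^{-x})$ and $s_j<\ell+1$,
\[
|\mathcal B(0)|\le\exp\big(-2me^{-\kappa(\ell+1)}\big)\le\exp(-2Ke^{-\kappa}).
\]
Let $\Psi$ be bounded and holomorphic on the disc. Integrate $\Psi(\zeta)/(\zeta\mathcal B(\zeta))$ over circles whose radii tend to one. The residue theorem gives
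\[
|\Psi(0)|\le|\mathcal B(0)|\sup|\Psi|+C_\ell\max_j|\Psi(\zeta_j)|,
\]
where $C_\ell$ depends only on the points $\zeta_j$. We apply this to $\Psi(\zeta)=e^{-s^2}\sum_{x\in Z}a_xf_x(s)$, where $a\in\ell^2(Z)$ is a finitely supported unit vector. Taking the supremum over $a$, and using \eqref{eq:ref} and \eqref{eq:bounded}, we get
\[
c_1\|f\|\le\|f\|_{\ell^2(Z)}\le\tfrac12c_1\|f\|+C_\ell\|f\|_{\ell^2(\Lambda)} .
\]
Thus $\Lambda$ is sampling for every $\ell>0$.

\textbf{Step 3.} We estimate the density. Let $x=(u_0,r_0)$ and $R\ge1$. By \eqref{eq:comp}, a point $(u,r)\in B(x,R)$ satisfies
\[
e^{-R}\le r/r_0\le e^R\qquad\text{and}\qquad\varrho(u,u_0)^2\le2e^Rrr_0 .
\]
The points of $Z_s$ at height $r$ are $\delta e^sr$-separated for $\varrho$. By comparing volumes in $N$, at most $C\big(1+(e^Rr_0/r)^{h/2}e^{-hs}\big)$ of them lie in $B(x,R)$. The heights that occur in $Z_s$ form a geometric progression with ratio $e^\delta$. Summing over them gives
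\[
\#(Z_s\cap B(x,R))\le C\big(R+e^{h(R-s)}\big),
\]
with $C$ independent of $x$, $R$ and $s$. Since $\mu(B(x,R))\asymp e^{hR}$, we conclude that
\[
D^+(\Lambda)\le Cme^{-h\ell}\le C(K+1)e^{(\kappa-h)\ell}.
\]
By \eqref{eq:kappa}, this is at most $\ve$ for large $\ell$.
\end{proof}

\subsection{Interpolating sets of large density}
Let $X$ now be the complex hyperbolic space of complex dimension $n\ge2$, and let $\Hs=A^2_\alpha$. We will place many points on each member of a family of complex geodesics that are far apart. Let $e_1$ be the first unit vector of $\C^{n-1}$. In the coordinates $(u,r)$, put
\[
\Sigma_0=\big\{\big((\zeta e_1,0),\sqrt{1-|\zeta|^2}\big):|\zeta|<1\big\}\subseteq X,\qquad
\partial\Sigma_0=\{(\zeta e_1,0):|\zeta|=1\}\subseteq N .
\]
We call $\Sigma=g_{u,r}\Sigma_0$ the \emph{disc with top} $(u,r)$, and denote the corresponding circle in $N$ by $\partial\Sigma$. Every point of $\partial\Sigma$ has $\varrho$-distance $r$ from $u$. Moreover,
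\begin{equation}\label{eq:cone}
(v,\rho)\in\Sigma\quad\Longrightarrow\quad\rho\le r\ \text{ and }\ \varrho(v,\partial\Sigma)\le\rho .
\end{equation}
Indeed, for $\Sigma_0$ this follows from $1-|\zeta|\le\sqrt{1-|\zeta|^2}$.

\begin{lemma}\label{lem:discs}
For every $T>0$ there are $R_1>0$ and a family of discs, at mutual distance at least $T$, whose tops meet every ball of radius $R_1$ in $X$.
\end{lemma}
\begin{proof}
On $\partial\Sigma_0$ we have $\varrho^2=2|\zeta-\zeta'|$. Hence the part of any circle $\partial\Sigma$ in a $\varrho$-ball of radius $R$ can be covered by $O(\epsilon^{-2})$ balls of radius $\epsilon R$. Its $\epsilon R$-neighborhood has measure $O(\epsilon^{h-2}R^h)$, and $h\ge4$. So there is $c_0\in(0,1)$ such that, for any given circle, every $\varrho$-ball of radius $R$ contains a ball of radius $c_0R$ that misses the circle. Let $n_0$ bound the cardinality of an $R/2$-separated subset of a $\varrho$-ball of radius $R$. Put $a=2c_0^{-n_0}$ and $r_j=a^{-j}$.

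Let $L\ge4$, and let $N_j$ be a maximal $Lr_j$-separated subset of $N$. The candidates of level $j$ are the discs with tops $(u,r_j)$, $u\in N_j$. Start at some level $j_0$ and proceed through the levels $j\ge j_0$. Select a candidate of level $j$ if $\varrho(u,\partial\Sigma)\ge Lr_j$ for all selected discs $\Sigma$ of earlier levels. The selected family has two properties.
\begin{enumerate}[(a)]
\item If two distinct discs have top heights $r'\le r$, then their circles are at distance at least $(L-2)r'$.
\item For $j\ge j_0$, every $\varrho$-ball of radius $Lr_{j-1}$ contains a point $u$ such that $(u,r_j)$ is a selected top.
\end{enumerate}
Property (a) is immediate from the construction. To see (b), note that by (a) at most $n_0$ selected circles of earlier levels meet the given ball. The ball therefore contains a ball of radius $c_0^{n_0}Lr_{j-1}=2Lr_j$ that misses all of them. A point of $N_j$ within distance $Lr_j$ of the center of this smaller ball is selected.

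The set of candidates is countable, and a $\varrho$-ball contains finitely many points of each $N_j$. Letting $j_0\to-\infty$ along a subsequence, we obtain a family that satisfies (a), and satisfies (b) for all $j\in\Z$. By (b) and \eqref{eq:comp}, its tops meet every ball of some radius $R_1$.

Finally, let $(v,\rho)$ and $(v',\rho')$ lie on distinct discs of the family, with top heights $r\ge r'$. By (a) and \eqref{eq:cone}, we have $\varrho(v,v')+\rho\ge(L-3)\rho'$. Then \eqref{eq:comp} gives
\[
\cosh\dist\big((v,\rho),(v',\rho')\big)\ge\frac{(\varrho(v,v')+\rho)^2}{8\rho\rho'}\ge\frac{L-3}{8}.
\]
It remains to take $L$ large.
\end{proof}

For a disc $\Sigma$, let $\Hs_\Sigma$ be the closed span of $\{k_x:x\in\Sigma\}$.

\begin{lemma}\label{lem:riesz}
There is $T>0$ such that every family of discs at mutual distance at least $T$ satisfies
\[
\frac12\sum_\Sigma\|f_\Sigma\|^2\le\Big\|\sum_\Sigma f_\Sigma\Big\|^2\le\frac32\sum_\Sigma\|f_\Sigma\|^2
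\]
for all finite sums with $f_\Sigma\in\Hs_\Sigma$.
\end{lemma}
\begin{proof}
By \eqref{eq:kernel}, the restriction of $k$ to $\Sigma_0$ is
\[
d\,(1-|\zeta|^2)^{\alpha/2}(1-|\zeta'|^2)^{\alpha/2}(1-\zeta\overline{\zeta'})^{-\alpha}.
\]
This is a multiple of the reproducing kernel of $A^2_\alpha$ on the unit disc. Hence a fixed multiple $\nu_\Sigma$ of the hyperbolic area measure on $\Sigma$ satisfies
\[
\langle f,f'\rangle=\int_\Sigma f\overline{f'}\,d\nu_\Sigma\qquad\text{for }f\in\Hs_\Sigma,\ f'\in\Hs .
\]
Here we used that $f'$ agrees on $\Sigma$ with its projection onto $\Hs_\Sigma$.

Let $\nu=\sum_\Sigma\nu_\Sigma$, and let $F$ be the function that equals $|f_\Sigma|$ on $\Sigma$. Then $\int F^2\,d\nu=\sum_\Sigma\|f_\Sigma\|^2$. Applying the last formula on $\Sigma$, and then on $\Sigma'$ with $f'=k_x$, we get
\[
\sum_{\Sigma\ne\Sigma'}|\langle f_\Sigma,f_{\Sigma'}\rangle|\le\iint_{\dist(x,y)\ge T}F(x)F(y)|k(x,y)|\,d\nu(x)\,d\nu(y).
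\]
We use Schur's test with the weight $r(x)^n$, where $r(x)$ is the height of $x$. If $T>2$, a ball of radius one meets at most one disc, so $\nu(B(x,1))\le C$. The logarithms of $|k(x,\cdot)|$ and of $r(\cdot)$ are Lipschitz. Together with the invariance under the maps $g_{u,r}$, this gives
\[
\int_{\dist(x,y)\ge T}|k(x,y)|\frac{r(y)^n}{r(x)^n}\,d\nu(y)\le C\int_{\dist(o,y)\ge T-1}|k(o,y)|\,r(y)^n\,d\mu(y).
\]
By \eqref{eq:comp}, the last integral, taken over all of $X$, is at most
\[
C\int_0^\infty\!\!\int_N\frac{r^{\alpha-n-1}\,du\,dr}{(1+r^2+\varrho(u,0)^2)^\alpha}
\le C\int_0^\infty\frac{r^{\alpha-n-1}\,dr}{(1+r^2)^{\alpha-n}} .
\]
This is finite because $\alpha>n$. The constant in Schur's test therefore tends to zero as $T\to\infty$, and we choose $T$ so that it is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:no}]
In view of Theorem \ref{thm:sparse}, only $\Lambda'$ remains to be constructed. Take $T$ from Lemma \ref{lem:riesz}, and then take $R_1$ and a family of discs from Lemma \ref{lem:discs}. For a positive integer $m$, choose distinct points $p_1,\dots,p_m\in\Sigma_0\cap B(o,1)$. Let $\Lambda'$ consist of all points $g_{u,r}p_i$, where $1\le i\le m$ and $(u,r)$ runs through the tops of the family. This set is separated.

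The kernels $k_{p_1},\dots,k_{p_m}$ are linearly independent. By (I), the $m$ kernels on each disc form a Riesz sequence, with bounds that do not depend on the disc. Lemma \ref{lem:riesz} now shows that $\Lambda'$ is interpolating.

The balls of radius $R_1$ around the tops cover $X$. Hence, for large $R$ and all $x\in X$,
\[
\#(\Lambda'\cap B(x,R))\ge m\,\frac{\mu(B(x,R-R_1-1))}{\mu(B(o,R_1))}\ge c\,m\,\mu(B(x,R)),
\]
where $c>0$ does not depend on $m$. Taking $m\ge1/(c\ve)$ completes the proof.
\end{proof}

\end{document}
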